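\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bR}{\bar R}
\DeclareMathOperator{\gin}{gin}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\codim}{codim}

\title{The Moreno-Soc\'ias Conjecture for Forms of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that general forms of large and nearly equal degree have an almost revlex initial ideal, in any number of variables and in characteristic zero. This determines the generic initial ideal in every degree, and gives the strong Lefschetz property for all general linear sections.
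\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a field of characteristic $0$ and let $R=K[x_1,\dots,x_n]$. Ideals and modules are graded, and initial ideals are taken in the revlex order. A monomial ideal is \emph{almost revlex} if it contains every monomial that is larger than, and has the same degree as, one of its minimal generators. Such an ideal is determined by its Hilbert function.

Kuzmanovski \cite{Kuz} showed that the generic initial ideal of a complete intersection is almost revlex in a fixed number of degrees past its initial degree, provided the gaps between the generator degrees are fixed and the initial degree is large. He conjectured that it is almost revlex in all degrees. Some genericity is needed for this. Modulo a general linear form, $(x_1^3,\dots,x_4^3)$ has Hilbert function $1,3,6,6,3$, and the double conic through five points shows that the cube of a second linear form is not bijective from degree $1$ to degree $4$. An almost revlex generic initial ideal would force it to be bijective \cite{HW}. For general forms, the assertion is a well-known conjecture.

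\begin{con}[Moreno-Soc\'ias \cite{MS}]
The initial ideal of an ideal generated by general forms is almost revlex.
\end{con}

\subsection{Generic Initial Ideals of General Forms}
We write $[\,\cdot\,]$ for the truncation of a power series before its first nonpositive coefficient.

\begin{thm}\label{Main}
Let $n,r\geq1$. There exist $D_{n,r}$ and $\varepsilon_{n,r}>0$ such that if
\[
D_{n,r}\leq d_1\leq\cdots\leq d_r\leq(1+\varepsilon_{n,r})d_1
\]
and $I\subseteq R$ is generated by general forms of degrees $d_1,\dots,d_r$, then $\gin(I)=\ini(I)$ is the almost revlex ideal whose quotient has Hilbert series
$\left[\prod_{i=1}^r(1-T^{d_i})/(1-T)^n\right]$.
\end{thm}

For $r\leq n$ this proves the conjecture of \cite{Kuz} for general complete intersections, in all degrees at once, under a weaker condition on the gaps than the one used there. We do not obtain explicit values for the two constants.

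\subsection{Results on Lefschetz Properties}
\begin{cor}\label{Lef}
Let $I$ be as in Theorem \ref{Main}. Then $R/I$, and its quotient by any number of general linear forms, has the strong Lefschetz property. In particular, for a general linear form $\ell$ and every $a\geq1$, the Hilbert series of $R/(I,\ell^a)$ is
$\left[(1-T^a)\prod_i(1-T^{d_i})/(1-T)^n\right]$.
\end{cor}

Theorem \ref{Main} says more than Corollary \ref{Lef}. The Lefschetz properties count the minimal generators of $\gin(I)$ with given exponents of the last variable, whereas the theorem identifies the monomials.

\subsection{Some History}
The Moreno-Soc\'ias Conjecture is known in two variables, for complete intersections in three variables \cite{Cim}, and for certain rapidly increasing degree sequences \cite{CP,CG}. Kudo and Yokoyama \cite{KY} reduce each instance to finding one example. Pardue \cite{Par} showed that it implies Fr\"oberg's Conjecture \cite{Fro}, which predicts the Hilbert series above. That weaker statement is known for $n\leq3$ \cite{Fro,Ani} and for $r\leq n+1$ \cite{Sta}. For forms of one degree $d$ it is known in degrees $d+1$ and $d+2$ \cite{HL,BDL} and for many large $r$ \cite{Nen}. See \cite{Wang} for partial results on six forms in four variables.

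The Eisenbud--Green--Harris Conjecture, which motivated \cite{Kuz}, has since been proved in characteristic $0$ \cite{OAI}. The weak Lefschetz property for arbitrary complete intersections remains open \cite{BMMN}, and we do not address it.

Several of our tools have precedents. Lemma \ref{Wong} is a graded variant of the Wong sequences of \cite{IKQS}. Differentiating a kernel along a generic parameter is the mechanism behind the Grauert--M\"ulich Theorem. Our stability condition is an asymptotic form of the normalized matching property. Specializing so that a small, rigid part of the problem absorbs the last discrepancy is in the spirit of the Horace method \cite{AH}.

\subsection{Organization of the Paper}
Section \ref{Back} fixes notation. Section \ref{Kernels} shows that if subspaces of a module expand under multiplication, then a generic form has maximal rank outside a very short range of degrees. Section \ref{Stable} proves the required expansion for all Koszul homology modules. To eliminate the exceptional range we make the forms vanish on a small scheme. We treat such forms on projective space in Section \ref{Base} and on a thickened hyperplane in Section \ref{Thick}. In Section \ref{Proof} we perturb the base scheme away and prove Theorem \ref{Main}.

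\section{Background definitions and notation}\label{Back}
Fix $r$. It suffices to prove Theorem \ref{Main} for large $d$ along any sequence of degrees with $d=d_1\to\infty$ and $d_i/d\to1$. All objects depend on the term of this sequence, and we pass to subsequences freely.

A statement holds \emph{below $\gamma$} if, for each $\epsilon>0$ and all large $d$, it holds in all degrees $\leq(\gamma-\epsilon)d$. We define \emph{above $\gamma$} in the same way. We write $A\lesssim B$ if $A\leq(1+o(1))B$, uniformly in the subspaces and fields involved. Bounded shifts of grading are ignored. Put $w=\lceil\log^4d\rceil$.

An element of a vector space is \emph{generic} if its coordinates are algebraically independent over a field of definition of the objects chosen before it. We enlarge $K$ without comment. Generic forms and general forms have the same initial ideal, which is also their generic initial ideal.

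Until Section \ref{Thick}, $R=K[x_1,\dots,x_m]$ and $\ell=x_m+\sum_{i<m}c_ix_i$ is a generic linear form. We identify $R/(\ell)$ with $\bR=K[x_1,\dots,x_{m-1}]$ and denote restriction by a bar. The graded dual of $M$ is $M^*$. Koszul homology satisfies
\begin{equation}\label{LES}
0\to H_j(f)/\ell H_j(f)\to H_j(\bar f)\to(0:_{H_{j-1}(f)}\ell)(-1)\to0.
\end{equation}
If $f_1,\dots,f_r$ have no common zero, then $H_j(f)^*\cong H_{r-m-j}(f)(\sum d_i-m)$.

Let $\kappa_{m,r}(t)$ be the coefficient of $T^t$ in $\prod_{i\leq r}(1-T^{d_i})/(1-T)^m$, and let
\[
\chi_{m,r}(\sigma)=\frac1{(m-1)!}\sum_j(-1)^j\binom rj(\sigma-j)_+^{m-1}.
\]
Then $\kappa_{m,r}(t)=(\chi_{m,r}(t/d)+o(1))d^{m-1}$. When $m=1$ we require $t/d$ to stay away from the integers. The derivative of $\chi_{m,r}$ is $\chi_{m-1,r}$, and
\begin{equation}\label{Diff}
\chi_{m,r}(\sigma)=\chi_{m,r-1}(\sigma)-\chi_{m,r-1}(\sigma-1).
\end{equation}
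For $r\geq m$ the function $\chi_{m,r}$ is supported on $[0,r]$, and $|\chi_{m,r}|$ is symmetric about $r/2$.

\begin{lem}\label{Zeros}
For $r\geq m$ there are numbers $0=z_0<\cdots<z_{r-m+1}=r$, written $z_j(m,r)$, such that $(-1)^j\chi_{m,r}>0$ on $(z_j,z_{j+1})$. If $m\geq2$ and $1\leq j\leq r-m$, then
\[
z_j(m-1,r)<z_j<z_{j+1}(m-1,r)\quad\text{and}\quad z_{j-1}(m,r-1)+1<z_j<z_j(m,r-1).
\]
\end{lem}
\begin{proof}
For $m=1$ we have $z_j=j$. Let $m\geq2$. By induction, $\chi_{m,r}$ is strictly monotone on $r-m+2$ consecutive closed intervals. It vanishes at $0$ and $r$, so it has at most $r-m$ other zeros in $[0,r]$. If it has exactly that many, the first pair of inequalities holds.

Now induct on $r$, proving also that $z_{j+1}-z_j>1$. The case $r=m$ is clear. Put $y_j=z_j(m,r-1)$. By \eqref{Diff}, $\chi_{m,r}$ has sign $(-1)^{j-1}$ at $y_{j-1}+1$ and sign $(-1)^j$ at $y_j$. This produces all $r-m$ zeros and the second pair of inequalities. Finally, $[y_j,y_j+1]\subsetneq[z_j,z_{j+1}]$.
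\end{proof}

\begin{lem}\label{Growth}
\begin{enumerate}
\item If $M$ is generated in degree $0$ and $0<u\leq t$, then $\dim M_t\leq(t/u)^{m-1}\dim M_u$.
\item If $M$ has no socle in degrees $u,\dots,v-1$, then for $U\subseteq M_u$ and $u\leq t<v$,
\[
\dim R_{t-u}U\geq\left(\frac{v-t}{v-u}\right)^{m-1}\dim U.
\]
\end{enumerate}
\end{lem}
\begin{proof}
For (1), pass to an initial module. It suffices to show that the proportion of monomials of degree $i$ lying in a monomial ideal is nondecreasing in $i$. Join $x^\alpha$ to $x_jx^\alpha$ with weight $\alpha_j+1$. The total weight is $i+m$ at each monomial of degree $i$, and $i+1$ at each monomial of degree $i+1$. Double counting gives the claim. For (2), apply (1) to the dual of $(RU)_{\leq v}$, which is generated in degree $-v$.
\end{proof}

\section{Kernels of Generic Forms}\label{Kernels}
\begin{lem}\label{Wong}
Let $\fa$ be an ideal generated in degrees $\leq k$, let $\fb=\fa^2$, and let $e>3k$. Let $P,Q$ be graded modules with an $R$-bilinear graded pairing $\fa\times P\to Q$. Let $g\in\fa_e$ be generic, and put $u_j=u+\binom j2$. There are subspaces $U_j\subseteq P_{u_j}$ such that $U_0$ is the kernel of $g$ on $P_u$ and, for all $j$,
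\[
\fb_{e+j}U_j\subseteq gP,\qquad U_{j+1}\supseteq\{v\in P_{u_{j+1}}\mid gv\in\fb_{e+j}U_j\}.
\]
\end{lem}
\begin{proof}
For $h\in\fa_e$ defined over the ground field, let $\partial_h$ be differentiation with respect to the coefficients of $g$ in the direction $h$, so that $\partial_hg=h$. Let $N^0$ be the kernel of $g$ on $P$. Let $N^j$ be the submodule spanned by the derivatives of order $\leq j$ of elements of $N^0$ in directions from $\fb_e$.

We first show that for $h_0,h_1\in\fb_e$ and $v\in N^0_u$,
\begin{equation}\label{Swap}
h_0\partial_{h_1}v-h_1\partial_{h_0}v\in\fb_{e-1}N^0_{u+1}.
\end{equation}
If $y,y'$ are variables and $h\in\fa_{e-1}$, then $y\partial_{y'h}v-y'\partial_{yh}v\in N^0$, because $g\partial_{yh}v=-yhv$. Write $h_0\otimes h_1$ for the class of $h_0\partial_{h_1}v$ modulo $\fb_{e-1}N^0_{u+1}$. Exchanging one variable at a time, we get
\[
bp\otimes p'h=bp'\otimes ph\qquad(b\in\fb,\ h\in\fa,\ \deg p=\deg p').
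\]
By linearity we may take $h_0=p_1p_2\mu\mu'$ and $h_1=p_3p_4\mu''$, with $p_i\in\fa_k$, monomials $\mu,\mu',\mu''$, and $\deg\mu=k$. Exchanging $\mu$ with $p_3$, and then $p_1$ with $\mu$, interchanges $p_1$ and $p_3$. In the same way we interchange $p_2$ and $p_4$. Lastly we exchange $\mu\mu'$ with $\mu''$. Thus $h_0\otimes h_1=h_1\otimes h_0$, which is \eqref{Swap}.

Next we prove by induction on $j$ that, in every degree $u$,
\begin{equation}\label{Step}
\fb_{e+j}N^j_u\subseteq gN^{j+1}_{u+j}.
\end{equation}
Applying $\partial_{h_0}\cdots\partial_{h_j}$ to $gv=0$ gives
\[
g\,\partial_{h_0}\cdots\partial_{h_j}v+\sum_{i=0}^jh_i\prod_{i'\neq i}\partial_{h_{i'}}v=0.
\]
This settles $j=0$. For $j\geq1$, differentiating \eqref{Swap} shows that the $j+1$ summands agree modulo $\fb_{e-1}N^{j-1}_{u+1}$. Each therefore lies in $gN^{j+1}_u+\fb_{e-1}N^{j-1}_{u+1}$. Multiply by $R_j$ and use the inductive hypothesis, which also covers derivatives of lower order. This proves \eqref{Step}. Since $N^{j+1}$ contains the kernel of $g$, we may take $U_j=N^j_{u_j}$.
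\end{proof}

We will use at most $\log^2d$ steps of this construction, so that $u_j+j\leq u+w$.

\section{Stable Modules}\label{Stable}
Let $\phi$ be a bounded, positive, continuous function on $(\alpha,\omega)$. The \emph{size} of a subspace $U\subseteq M_u$ is
\[
\theta(U)=\frac{\dim U}{\phi(u/d)\,d^{m-1}}.
\]
We call $M$ \emph{stable with profile $\phi$} if the following hold.
\begin{enumerate}
\item $M$ vanishes below $\alpha$ and has no socle below $\omega$.
\item $\theta(R_{t-u}U)\gtrsim\theta(U)$ whenever $u\leq t$, the ratios $u/d,t/d$ lie in a fixed compact subinterval of $(\alpha,\omega)$, and $U\subseteq M_u$ is defined over any extension field.
\end{enumerate}
We call $M$ \emph{strictly stable between $\sigma<\sigma'$} if there is also $c>0$ such that
\[
\theta(R_{t-u}U)\gtrsim\min\{(1+c)\theta(U),4/5\}
\]
whenever, in addition, $u\leq\sigma d$ and $t\geq\sigma'd$.

\begin{prp}\label{Transfer}
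Let $m\geq2$ and $\alpha'\leq\alpha<\pi<\omega\leq\omega'$, and let $M$ vanish below $\alpha$. Suppose there are stable $\bR$-modules $E$ and $E'$, with profiles $\phi_0$ on $(\alpha',\pi)$ and $\phi_1$ on $(\pi,\omega')$, such that
\[
M/\ell M\hookrightarrow E\ \text{ below }\pi,\qquad(0:_M\ell)\cong E'\ \text{ below }\omega.
\]
Suppose that a continuous function $\phi$ is given by $\int_\alpha^\sigma\phi_0$ for $\sigma\leq\pi$ and by $\int_\sigma^\omega\phi_1$ for $\sigma\geq\pi$. Then $M$ is stable with profile $\phi$.
\end{prp}
\begin{proof}
The socle of $M$ lies in $(0:_M\ell)$, so it vanishes below $\omega$. By Lemma \ref{Growth}(2), passing from degree $(\pi-\epsilon)d$ to degree $(\pi+\epsilon)d$ costs at most a factor $1-O(\epsilon)$. We may therefore treat the two sides of $\pi$ separately. Choose $\ell$ generic over the field of definition of $U\subseteq M_u$, and abbreviate $\phi(u/d)$ to $\phi_u$.

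{\it Case 1: $u\leq t$ are below $\pi$.} Here $\ell$ is injective. For $s\leq u$ let $Y_s\subseteq E_s$ consist of the classes of those $v\in M_s$ with $\ell^{u-s}v\in U$. Differentiating with respect to $c_i$ gives
\[
\ell^{u-s-1}\bigl((u-s)x_iv+\ell\,\partial v\bigr)\in U.
\]
Hence $\bR_1Y_s\subseteq Y_{s+1}$ for $s<u$. Let $Y$ be the submodule generated by these spaces. The $\ell$-adic filtration gives
\[
\dim U=\sum_{s\leq u}\dim Y_s,\qquad\dim R_{t-u}U\geq\sum_{s\leq t}\dim Y_s.
\]
Put $\theta_*=\theta(Y_u)$. Stability of $E$ gives $\theta(Y_s)\lesssim\theta_*$ for $s\leq u$ away from $\alpha d$, and $\theta(Y_s)\gtrsim\theta_*$ for $s\geq u$. By Lemma \ref{Growth}(2), the degrees within $\epsilon d$ of $\alpha d$ contribute $O(\epsilon)\theta_*d^{m-1}$. Therefore
\begin{equation}\label{Up}
\theta(U)\lesssim\theta_*,\qquad\theta(R_{t-u}U)\phi_t\gtrsim\theta(U)\phi_u+\theta_*(\phi_t-\phi_u).
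\end{equation}

{\it Case 2: $u\leq t$ are above $\pi$.} For $s\geq u$ put $Y_s=\ell^{s-u}U\cap(0:\ell)$. If $v\in U$ and $\ell^{j+1}v=0$, then $\ell^{j+1}\partial v=-(j+1)x_i\ell^jv$. Again $\bR_1Y_s\subseteq Y_{s+1}$. Moreover,
\[
\dim U=\dim\ell^{t-u}U+\sum_{u\leq s<t}\dim Y_s,\qquad\dim\ell^{t-u}U\geq\sum_{s\geq t}\dim Y_s.
\]
Put $\theta_*=\theta(Y_t)$ and $\Theta=\theta(\ell^{t-u}U)$. Stability of $E'$ gives
\begin{equation}\label{Down}
\Theta\gtrsim\theta_*,\qquad\theta(U)\phi_u\lesssim\Theta\phi_t+\theta_*(\phi_u-\phi_t).
\end{equation}
Each of \eqref{Up} and \eqref{Down} implies $\theta(R_{t-u}U)\gtrsim\theta(U)$.
\end{proof}

\begin{lem}\label{Strict}
Keep the hypotheses of Proposition \ref{Transfer}.
\begin{enumerate}
\item If $\alpha=0$ and $E$ agrees with $\bR$ below $1$, with profile $\sigma^{m-2}/(m-2)!$ there, then $M$ is strictly stable between any two points of $(0,\pi)$.
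\item If $\omega=0$ and $E'$ agrees with $\bR^*$ above $-1$, with the reflected profile there, then $M$ is strictly stable between any two points of $(\pi,0)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may take $u=\lfloor\sigma d\rfloor$ and $t=\lceil\sigma'd\rceil$. Fix $0<\gamma<\min\{1,|\sigma|,|\sigma'|\}$ and a much smaller $\zeta>0$. We omit rounding.

(1) If $Y_{\zeta d}=0$, then $\theta(U)\lesssim(1-c)\theta_*$ for a fixed $c>0$. Otherwise $Y$ contains the multiples of a form of degree $\zeta d$, so $\theta_*\gtrsim\theta(Y_{\gamma d})\geq9/10$. In both cases \eqref{Up} gives the claim.

(2) For $\zeta d/2\leq s\leq\gamma d$, the annihilators of the spaces $Y_{-s}$ form part of an ideal of $\bR$. If this ideal is zero in degree $\zeta d$, then $Y_{-s}=\bR_s^*$ for $\zeta d/2\leq s\leq\zeta d$. Otherwise, by Noether normalization, the quotient in degrees $\geq\zeta d$ is generated in degree $\zeta d$ over a polynomial ring in $m-2$ variables. It is zero if $m=2$. Lemma \ref{Growth}(1) then gives $\theta(Y_{-s})\gtrsim2\theta(Y_{-\gamma d})\gtrsim2\theta_*$ for $2\zeta d\leq s\leq3\zeta d$.

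In either case the sizes are $\gtrsim\min\{2\theta_*,1\}$ on an interval of length proportional to $d$. Hence $\Theta\gtrsim\min\{(1+c)\theta_*,9/10\}$, and \eqref{Down} gives the claim.
\end{proof}

\begin{thm}\label{Koszul}
Let $f_1,\dots,f_r$ be generic forms, with $r\geq m$. For $0\leq j\leq r-m$, the module $H_j(f)$ vanishes below $z_j$ and above $z_{j+1}$. It is stable with profile $|\chi_{m,r}|$ on $(z_j,z_{j+1})$, and its dual is stable with the reflected profile.
\end{thm}
\begin{proof}
By duality it suffices to prove the vanishing below $z_j$ and the stability of $H_j(f)$. We induct on $m$ and then on $r$. If $m=1$, then $H_j(f)$ is a sum of $\binom{r-1}j$ copies of $K[x_1]/(x_1^{d_1})$, generated in degrees $jd+o(d)$, and the claim is clear. Let $m\geq2$.

The vanishing is trivial for $r=m$. For $r>m$ put $f'=(f_1,\dots,f_{r-1})$, $g=f_r$ and $e=d_r$. Fix $j\geq1$, and take $\eta$ slightly smaller than $z_j$. By Lemma \ref{Zeros} and \eqref{Diff}, both $\eta-1$ and $\eta$ lie in the interval of stability of $H_{j-1}(f')$, and its profile is larger at $\eta$. So there is $c>0$ such that
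\[
\dim R_\delta U\geq(1+c)\dim U
\]
for all subspaces $U\subseteq H_{j-1}(f')_u$ with $u=(\eta-1)d+o(d)$ and $\delta=d+o(d)$. Apply Lemma \ref{Wong} with $\fa=R$ and $P=Q=H_{j-1}(f')$. If $U_0\neq0$, then $\dim U_i\geq(1+c)^i$, which is impossible for $i$ near $\log^2d$. Thus $g$ is injective in degree $u$. As there is no socle, it is injective in all lower degrees.

Now $H_j(f)$ is an extension of $(0:_{H_{j-1}(f')}g)(-e)$ by a quotient of $H_j(f')$. Both vanish below $z_j$, so $H_j(f)$ does too.

Stability follows from \eqref{LES} and Proposition \ref{Transfer}, with $E=H_j(\bar f)$, $E'=H_{j+1}(\bar f)$ and $\pi=z_{j+1}(m-1,r)$.
\end{proof}

\section{Forms with Base Points}\label{Base}
Let $m\geq2$. Let $Z\subseteq\mathbb P^{m-1}$ be a zero-dimensional local complete intersection of length $L$ whose ideal $\fa$ is $k$-regular, with $k=o(d)$. Then $L=o(d^{m-1})$, and $\fa_t\to\bR_t$ is surjective for $t\geq k$. By \cite{Cha}, $\fb=\fa^2$ is $2k$-regular. In degrees $\geq2k$ it is therefore saturated and has codimension $mL$.

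Let $f_1,\dots,f_r$ be generic in $\fa$. Their restrictions to a generic hyperplane are generic forms. Any $m-1$ of them generate $\fa$ locally along $Z$, and any $m$ of them have no common zero outside $Z$. For a given $q\leq r$ we write
\[
f=(f_1,\dots,f_q),\quad I=(f),\quad M=R/I,\quad N=\fa/I,\quad z=z_1(m,q),\quad\pi=z_1(m-1,q).
\]
Primes denote the same objects for $q-1$, and we put $g=f_q$ and $e=d_q$. By \eqref{Diff} and Lemma \ref{Zeros}, if $q>m$ then
\begin{equation}\label{Order}
0<z-1<\pi'<z<z',\qquad\chi_{m,q-1}(z-1)=\chi_{m,q-1}(z).
\end{equation}

The next construction is used here with $S=R$, and in Section \ref{Thick} with $S=R/(x_m^a)$. For an ideal $\fc\supseteq\fa$ of colength $\lambda$, consider
\begin{equation}\label{Map}
g:P_{t-e}\to Q_t,\qquad P=\fc S/I'S,\qquad Q=\fc\fa S/\fc I'S.
\end{equation}
Suppose that the higher Koszul homology of $f'$ on $S$ vanishes in degrees $t-e$ and $t$. The kernel of \eqref{Map} is then the space of syzygies of $f$ over $S$ with entries in $\fc$, modulo Koszul syzygies. In all our cases $\fc\fa$ has codimension $L+(m-1)\lambda$ in degree $t$. Koszul syzygies have entries in $\fc$, so $\fc I'S$ has codimension $(q-1)\lambda$ in $I'S$. Hence
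\begin{equation}\label{Count}
\Delta_t:=\dim Q_t-\dim P_{t-e}=\psi_t-L+(q-m+1)\lambda,
\end{equation}
where $\psi_t$ is the Euler characteristic in degree $t$ of the Koszul complex of $f$ on $S$.

We say that the \emph{dichotomy holds at $\eta$} if, whenever $t/d\to\eta$ and $d$ is large, \eqref{Map} is injective in degree $t$ or surjective in degree $t+w$. In that case,
\begin{equation}\label{Use}
\Delta_{t+w}>0\ \Rightarrow\ \text{injective in degree }t,\qquad\Delta_{t-w}<0\ \Rightarrow\ \text{surjective in degree }t.
\end{equation}
Surjectivity in one such degree implies surjectivity in all higher degrees.

\begin{lem}\label{CB}
If $G=R/(f_1,\dots,f_{m-1})$, then $(0:_G\fa)$ vanishes below $m-1$.
\end{lem}
\begin{proof}
The ring $G$ is Gorenstein of dimension one. Hence $(0:_G\fa)$ is the canonical module of $R/\fa$, shifted up by $\sum_{i<m}d_i-m$. That canonical module vanishes in degrees $\leq-k$.
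\end{proof}

\begin{thm}\label{Points}
Let $m\leq q\leq r$.
\begin{enumerate}
\item $H_j(f)=0$ below $z$ for all $j\geq1$, and $I=\fa$ above $z$.
\item $M$ is stable with profile $\chi_{m,q}$ on $(0,z)$, and strictly stable between any two points of $(0,\pi)$. The reflected statements hold for $N^*$.
\item If $q>m$, $S=R$, and $\fc$ is $R$ or $\fa$, then the dichotomy holds at $z$.
\end{enumerate}
\end{thm}
\begin{proof}
{\it Statement (1) for $q=m$.} We have $H_1(f)=(0:_G\fa)(-d_m)$, so Lemma \ref{CB} applies. Above $m-1$, the ring $G$ agrees with the ring of sections on the finite scheme it defines. There $f_m$ generates the ideal of $Z$. Hence $I=\fa$ above $m$.

{\it Statement (1) implies (2).} By \eqref{LES}, the module $(0:_M\ell)=(0:_N\ell)$ is a quotient of $H_1(\bar f)$, and agrees with it below $z$. Also $M/\ell M=H_0(\bar f)$, and $N/\ell N=H_0(\bar f)$ above $0$. Since $N$ vanishes above $z$, Theorem \ref{Koszul}, Proposition \ref{Transfer} and Lemma \ref{Strict} apply to both $M$ and $N^*$.

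{\it Statements (1) and (2) for $q-1$ imply (3).} Put $V=\chi_{m,q-1}(z)d^{m-1}$. Let $u=(z-1)d+o(d)$ and $t=zd+o(d)$. We claim that for some fixed $c>0$,
\begin{equation}\label{Exp}
\dim\fb_{t-u}U\geq\min\{(1+c)\dim U,\tfrac23V\},\qquad
\dim\fb_{t-u}W\geq\min\{(1+c)\dim W,\tfrac23V\}
\end{equation}
for all $U\subseteq P_u$ and $W\subseteq Q_t^*$. Here $\fb_{t-u}W\subseteq P_u^*$.

Regard $U$ as a subspace of $M'_u$. Its $\ell$-adic leading terms are subspaces $U_s\subseteq H_0(\bar f')_s$ with $s\leq u$. Since $\fb_{2k}$ restricts onto $\bR_{2k}$, the leading terms of $\fb_{2k}U$ contain the spaces $\bR_{2k}U_s$. Lemma \ref{Growth}(2) gives $\dim\fb_{2k}U\gtrsim\dim U$. Strict stability of $M'$ and \eqref{Order} now give the first inequality.

For the second, observe that $Q$ vanishes above $z'$ and that $Q/\ell Q=H_0(\bar f')$ above $1$. Thus $\ell$ is injective on $Q^*$ and on $N'^*$ in degrees $\leq-t+2k$. Above $1$ there is a surjection $H_1(\bar f')\to(0:_Q\ell)$: lift a syzygy to a vector $(a_i)$ with entries in $\fc$, and send it to $\ell^{-1}\sum a_if_i$. So $Q^*/\ell Q^*$ and $N'^*/\ell N'^*$ both embed in $H_1(\bar f')^*$ in this range. The map $Q^*\to N'^*$ given by $p\in\fb$ induces multiplication by $\bar p$ there. The same leading-term argument shows that $\fb_{2k}W\subseteq N'^*$ has dimension $\gtrsim\dim W$. Apply strict stability of $N'^*$, and use $N'\subseteq P$. This proves \eqref{Exp}.

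Suppose that \eqref{Map} is not injective, and take the spaces $U_j$ of Lemma \ref{Wong}. We have $\dim U_{j+1}\geq\dim\fb_{e+j}U_j$. After $O(\log d)$ steps, \eqref{Exp} gives $\dim U_j\geq\frac23V$, that is, $\codim U_j\leq(\frac13+o(1))V$. From then on let $W_j=(\fb_{e+j}U_j)^\perp$. Then $\fb_{e+j}W_j\subseteq U_j^\perp$, so
\[
\codim U_{j+1}\leq\dim W_j\leq(1+c)^{-1}\codim U_j.
\]
After $O(\log d)$ more steps $W_j=0$. Since $\fb_{e+j}U_j\subseteq gP$, the map is surjective.

{\it Statement (3) implies (1).} Take $\fc=R$, so that $\Delta_t=\kappa_{m,q}(t)-L$. The function $\chi_{m,q}$ changes sign at $z$. By \eqref{Use}, the map is injective in some degree $zd+o(d)$ and surjective in another. Injectivity passes to lower degrees because $M'$ has no socle there. This gives (1) and completes the induction.
\end{proof}

\begin{cor}\label{Eval}
Let $Z$ consist of $L=o(d^{m-1})$ generic points, and let $q=r>m$. Suppose that $t/d\to z$ and $|\kappa_{m,r}(t)|+wd^{m-2}=o(L)$. Then $I_t=\fa_t$, and evaluation at $Z$ embeds $H_1(f)_t$ in $(K^r)^L$ as a subspace of dimension $L-\kappa_{m,r}(t)$.
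\end{cor}
\begin{proof}
Here $k=O(L^{1/(m-1)})=o(d)$. In degrees $t\pm w$, \eqref{Count} equals $-L+o(L)$ for $\fc=R$ and $(r-m)L+o(L)$ for $\fc=\fa$. Apply \eqref{Use}.
\end{proof}

\section{Powers of a Linear Form}\label{Thick}
From now on $R=K[x_1,\dots,x_n]$ with $n\geq3$, and $\bR=R/(x_n)$. Let $\bar\fa\subseteq\bR$ be the ideal of $\nu=\lfloor d^{n-9/4}\rfloor$ generic points, and let $b=\lfloor d^{1/2}\rfloor$. Put
\[
\fc_j=\bar\fa R+(x_n^j)\quad(0\leq j\leq b),\qquad\fa=\fc_b.
\]
Section \ref{Base} applies to $\fa$, with $L=b\nu$, and we keep its notation. It also applies to $\bar\fa$, in which the restrictions $\bar f_i$ are generic. Formula \eqref{Count} holds for $\fc=\fc_j$ with $\lambda=j\nu$, because $\fc_j\fa=\bar\fa^2R+x_n^j\bar\fa R+(x_n^{j+b})$. Note that $wd^{n-2}=o(b\nu)$. We allow $q=n-1$, in which case $z=\infty$.

\begin{lem}\label{Slices}
Let $q\geq n-1$, $E=M/x_nM$ and $F=N/x_nN$. Then $E$ is stable with profile $\chi_{n-1,q}$ on $(0,\pi)$, and strictly stable between any two points of $(0,z_1(n-2,q))$. The reflected statements hold for $F^*$. Moreover, $F$ vanishes above $\pi$, and $x_n$ is injective on $M$ below $\pi$.
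\end{lem}
\begin{proof}
The statements about $E$ and $x_n$ follow from Theorem \ref{Points} for $\bar\fa$ and from \eqref{LES}.

The module $F$ is the quotient of $\fa/x_n\fa=\bar\fa\oplus(\bR/\bar\fa)(-b)$ by the classes of the $f_i$. These classes span the fiber at each of the $\nu$ points, so $F=\bar\fa F$ above $1$. Also $F$ is generated in degrees $\leq k$ and is killed by $(\bar f)$, which equals $\bar\fa$ above $\pi$. Hence $F$ vanishes above $\pi$.

Replace the term $\bR$ of the Koszul complex of $\bar f$ by $\fa/x_n\fa$. The resulting complex has $H_0=F$, and its first homology is contained in $H_1(\bar f)$. Above $0$, a generic linear form of $\bR$ is injective on this complex, and the quotient is the Koszul complex of generic forms in $n-2$ variables. So the proof of Theorem \ref{Points}(2) for $N^*$ applies to $F^*$.
\end{proof}

The quotient $M/x_n^aM$ is filtered by shifts of $E$. The next lemma turns expansion in $E$ into expansion in such a quotient.

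\begin{lem}\label{Flow}
Let $E$ be a stable $\bR$-module with profile $\phi$ on $(\alpha,\omega)$, and suppose that $\phi$ stays continuous when extended by zero. Let $\mu=\phi(\sigma)\,d\sigma$. Let $J,J'\subseteq[\alpha,\omega]$ be closed intervals with $\mu(J)=\mu(J')=v>0$, and put $\iota=\min J$. Assume the following.
\begin{enumerate}
\item Every closed interval $T\subsetneq J$, including a point, satisfies $\mu((T+[0,1])\cap J')>\mu(T)$. We allow one exception, $T=\{\iota\}$, provided that $\min J'=\iota+1$ and $\phi(\iota+1)>\phi(\iota)$.
\item There are interior points $\sigma\in J$ and $\sigma'\in J'$ with $0<\sigma'-\sigma<1$, such that $E$ is strictly stable between two points of $(\sigma,\sigma')$.
\end{enumerate}
Then there is $c>0$ with the following property. Let $\delta=d+o(d)$. Let $X,X'$ be intervals of integers whose endpoints, divided by $d$, tend to those of $J,J'$. In the exceptional case assume $\min X'\leq\min X+\delta$. Given $U_s\subseteq E_s$ for $s\in X$, put $V_t=\sum_{0\leq t-s\leq\delta}\bR_{t-s}U_s$. Then
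\[
\sum_{t\in X'}\dim V_t\geq\min\Bigl\{(1+c)\sum_{s\in X}\dim U_s,\ \tfrac23vd^{n-1}\Bigr\}.
\]
\end{lem}
\begin{proof}
In this proof $o(1)$ refers to $d\to\infty$ followed by $\epsilon\to0$. Give $s\in X$ the weight $\mu_1(s)=(\phi(s/d)+\epsilon)/d$. Give $t\in X'$ the weight $\mu_2(t)=\phi(t/d)/d$, and discard $t$ unless $t/d\in[\alpha+\epsilon,\omega-\epsilon]$. Put
\[
\rho(s)=\frac{\dim U_s}{d^{n-1}\mu_1(s)},\qquad\rho'(t)=\frac{\dim V_t}{d^{n-1}\mu_2(t)}.
\]
Stability gives $\rho'(t)\geq(1-o(1))\rho(s)$ for $0\leq t-s\leq\delta$. When $s/d$ is close to $\alpha$, first use Lemma \ref{Growth}(2) to move to a nearby degree at which $0<\phi\leq\epsilon$.

For nonempty $A\subseteq X$ let $\Gamma(A)=(A+[0,\delta])\cap X'$. We claim that $\mu_2(\Gamma(A))/\mu_1(A)\geq1-o(1)$. We also claim that for each $\zeta>0$ this ratio is at least $1+c_\zeta>1$ when $\mu_1(A)\leq(1-\zeta)v$. Splitting $A$ at gaps longer than $\delta$, we may assume there are none. Then $\Gamma(A)$ depends only on the convex hull of $A$. By compactness we may assume that the rescaled hulls converge to an interval $T\subseteq J$. If $T=J$, then $\mu_2(\Gamma(A))\to v$. If $T$ is the exceptional point, use $A+\delta\subseteq\Gamma(A)$. Otherwise use (1). This proves both claims.

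Let $x=\sum\rho\mu_1$ and $y=\sum\rho'\mu_2$. After shrinking the $U_s$ we may assume $x\leq\frac23v$, and it suffices to prove $y\geq(1+c)x$. Let $\lambda_0$ be the largest number with $\mu_1(\rho\geq\lambda_0)>(1-\zeta)v$. We have
\[
x=\int_0^\infty\mu_1(\rho>\lambda)\,d\lambda,\qquad y\geq(1-o(1))\int_0^\infty\mu_2(\Gamma(\{\rho>\lambda\}))\,d\lambda.
\]
If the range $\lambda>\lambda_0$ contributes at least $\zeta x$ to the first integral, then $y\geq(1+\zeta c_\zeta-o(1))x$.

Otherwise $(1-\zeta)x\leq(v+o(1))\lambda_0$. For small $\zeta$ we have $\lambda_0\leq3/4$, and some $s$ with $s/d$ near $\sigma$ has $\rho(s)\geq\lambda_0$. By (2), $\rho'\geq(1+c')\lambda_0$ on a set of weight $c''$, where $c',c''>0$ do not depend on $\zeta$. Hence $y\geq((1-\zeta)v+c'c''-o(1))\lambda_0$. Taking $\zeta$ small enough finishes the proof.
\end{proof}

For $0<\eta<z$, let $\beta(\eta)$ be the least positive $\beta$ with $\chi_{n,q}(\beta)=\chi_{n,q}(\eta)$. Thus $\beta(\eta)\leq\pi$, and $\beta(\eta)=\eta$ when $\eta\leq\pi$.

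\begin{thm}\label{Bars}
Let $n-1\leq q\leq r$.
\begin{enumerate}
\item Let $t/d\to\eta\in(0,z)$. Then $x_n^{t-s}$ is injective on $M_s$ for $s$ below $\beta(\eta)$, and it maps $N_s$ onto $N_t$ for $s\leq t$ above $\beta(\eta)$.
\item Let $q\geq n$, $\pi<\eta<z$, $\xi=\beta(\eta)$, and $a/d\to\eta-\xi$. For $S=R/(x_n^a)$ and any $\fc=\fc_j$, the dichotomy holds at $\eta$.
\end{enumerate}
\end{thm}
\begin{proof}
For $q=n-1$, the $x_n$-torsion of $M$ is $(0:_M\fa)$. So (1) follows from Lemmas \ref{CB} and \ref{Slices}. Assume (1) for $q-1$. We first prove (2).

{\it Step 1: the intervals.} Let $\beta'=\beta'(\eta)$ be defined using $q-1$ forms, and let $\phi=\chi_{n-1,q-1}$ on $(0,\pi')$. Put
\[
J_1=[\max\{0,\xi-1\},\eta-1],\qquad J_2=[\xi,\beta'].
\]
We have $\eta-1<z-1\leq\pi'$. Since $\chi_{n,q}(\eta)>0$, also $\eta-1<\beta'$. The equality $\chi_{n,q}(\xi)=\chi_{n,q}(\eta)$ and \eqref{Diff} say that $\mu(J_1)=\mu(J_2)=:v$. Put $V=vd^{n-1}$.

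Because $\xi<\beta'$, statement (1) for $q-1$ and Theorem \ref{Points}(1) show that $f'$ has no higher Koszul homology on $S$ in the degrees we use. So \eqref{Count} applies.

For $T=[\gamma,\gamma']\subseteq J_1$, the difference $\mu((T+[0,1])\cap J_2)-\mu(T)$ is the sum of $\mu([\min J_1,\min\{\gamma,\xi\}])$ and
\[
\begin{cases}
\chi_{n,q}(\gamma'+1)-\chi_{n,q}(\xi)&\text{if }\gamma'+1\leq\beta',\\
\mu([\gamma',\eta-1])&\text{otherwise.}
\end{cases}
\]
It is positive unless $T=J_1$ or $T=\{\xi-1\}$. Moreover $\phi(\xi)-\phi(\xi-1)=\chi_{n-1,q}(\xi)>0$. So $(J_1,J_2)$ satisfies Lemma \ref{Flow}(1).

Passing to complements gives the same condition for $(-J_2,-J_1)$ and the reflected profile. The exceptional point there occurs only when $\beta'=\eta$, and then $\phi(\eta-1)>\phi(\eta)$ because $\chi_{n-1,q}(\eta)<0$. Finally, $\min J_1<z_1(n-2,q-1)$ by \eqref{Order} in $n-1$ variables. So Lemma \ref{Flow}(2) holds for both pairs, using points near the left ends of $J_1$ and $J_2$.

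{\it Step 2: expansion.} Put $B=2b$. Let $u=(\eta-1)d+o(d)$, $\delta=d+o(d)$ and $a'=a+o(d)$. We claim that there is $c>0$ such that:
\begin{enumerate}
\item[(a)] for $U\subseteq(M'/x_n^{a'}M')_u$, the space $x_n^BR_{\delta-B}U\subseteq M'/x_n^{a'+B}M'$ has dimension at least $\min\{(1+c)\dim U,\frac23V\}$;
\item[(b)] for $U\subseteq(N'/x_n^{a'}N')_u$ of codimension less than $\frac23V$, we have $\codim R_\delta U\leq(1+c)^{-1}\codim U$.
\end{enumerate}
Use the $x_n$-adic filtrations. In (a), the graded pieces of the source are the spaces $E'_s$ with $u-a'<s\leq u$. By (1) for $q-1$, those of the target include $E'_s$ for $u+\delta-B-a'<s\leq(\beta'-o(1))d$. Multiplication by $x_n^{i}\bR_j$ acts on leading terms as $\bR_j$. So (a) is Lemma \ref{Flow} for $E'$ and $(J_1,J_2)$, with $\delta-B$ in place of $\delta$.

In (b), the graded pieces in degree $u$ are the spaces $F'_s$ with $u-a'<s\leq u$. Those in degree $u+\delta$ are quotients of $F'_s$ with $u+\delta-a'<s\leq u+\delta$, and they vanish for $s\geq(\beta'+o(1))d$. Apply Lemma \ref{Flow} to $F'^*$, the pair $(-J_2,-J_1)$, and the leading terms of $W=(R_\delta U)^\perp$. Since $R_\delta W\subseteq U^\perp$, we obtain (b).

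{\it Step 3: growth.} Suppose that \eqref{Map} is not injective in degree $t$, and take the spaces $U_i$ of Lemma \ref{Wong}. Put $i_0=\lfloor\log^2d\rfloor$ and $a_i=a-(i_0-i)B$, so that $a_i=a+o(d)$.

The image of $U_0$ in $M'/x_n^{a_0}M'$ is nonzero. Otherwise, choose a nonzero $x_n^jy\in U_0$ with $a_0\leq j<a$ and $y\notin x_nM'$. Then $x_n^jgy\in x_n^aM'$, and $\deg gy=\xi d+o(d)$. By (1) for $q-1$ we may cancel $x_n^j$, so $\bar g\bar y=0$ in $E'$. This contradicts the vanishing of $H_1(\bar f)$ below $\pi$.

Now $x_n^B\in\fb$, so $x_n^BR_{e+i-B}U_i\subseteq gU_{i+1}$. By (a), the dimension of the image of $U_i$ in $M'/x_n^{a_i}M'$ grows by a factor $1+c$ at each step until it reaches $\frac23V$. After $O(\log d)$ steps, $U_i$ has codimension at most $(\frac13+o(1))V$ in $P$.

{\it Step 4: closing.} For $j\geq b$ with $j=o(d)$, let $P^j$ and $Q^j$ be the images of $x_n^j\fa$ in $P$ and in $Q$. Then $gP^j\subseteq Q^j$. Both $P^j$ and $Q^{j+B}$ are quotients of shifts of $N'/x_n^{a-j}N'$, compatibly with multiplication by $x_n^B$.

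Suppose that $U_i\cap P^j$ has codimension $y<\frac23V$ in $P^j$. By (b), $\fb_{e+i}U_i\cap Q^{j+B}$ has codimension at most $y/(1+c)$ in $Q^{j+B}$. Hence $U_{i+1}\cap P^{j+B}$ has codimension at most $y/(1+c)$ in $P^{j+B}$. After $O(\log d)$ more steps, $gP$ contains $Q^j$ in some degree between $t$ and $t+w$, for some $j=o(d)$.

By Lemma \ref{Slices}, $\fa=I+x_n\fa$ above $\pi$. Multiplying by $\fc$ and iterating gives $Q=gP+x_n^jQ$ above $\pi$. Since $x_n^jQ\subseteq Q^j$ and $\eta>\pi$, the map is surjective. This proves (2).

{\it Step 5: statement (2) implies (1).} Take $\fc=R$ and any pair $(\xi_1,\eta_1)$ as in (2), with exponent $a$. The limit of $\psi_t/d^{n-1}$ changes sign from positive to negative at $\eta_1$. By \eqref{Use}, there are $t_1,t_2=\eta_1d+o(d)$ such that $x_n^a$ is injective on $M_{t_1-a}$ and $N_{t_2}=x_n^aM_{t_2-a}$.

Choose $\eta_1$ slightly larger than $\eta$, or use Lemma \ref{Slices} directly if $\eta<\pi$. Since $x_n$ is injective below $\pi$, we get the injectivity in (1). Surjectivity is vacuous unless $\eta>\pi$. In that case choose $\eta_1$ slightly smaller than $\eta$. Then $N_t=x_n^aM_{t-a}\subseteq x_n^{a-b}N$, which gives the surjectivity.
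\end{proof}

\section{Applications to Initial Ideals}\label{Proof}
We use the following elementary fact. Let $\Phi_\tau$ be a family of linear maps that is regular at $\tau=0$. If its derivative maps $\ker\Phi_0$ onto $\operatorname{coker}\Phi_0$, then $\Phi_\tau$ is surjective for generic $\tau$. We apply this to $f+\tau h$, where $f$ has base points and $h$ is generic.

Index the base points by $1,\dots,\nu$, and let $A=K[x]/(x^b)$. Let $W\subseteq(A^r)^\nu$ be a subspace, and let $W_i\subseteq(K^r)^\nu$ be its space of leading terms of order $i$. Let $C$ be a quotient of $A^\nu$ by a subspace of $x^{b-1}A^\nu$, with graded pieces $C_j$. An element $h=\sum h^{(\sigma)}x^\sigma\in(A^r)^\nu$ defines a map $\Psi:W\to C$ by taking the scalar product at each point.

We call these data \emph{symmetric} if every permutation of the points is induced by an automorphism of their field of definition. This holds for everything constructed canonically from generic points, forms $f$ generic through them, and generic $h$. Indeed, these form the generic point of an irreducible variety on which the symmetric group acts.

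\begin{lem}\label{Perturb}
Suppose that the data are symmetric, and that for $\sigma\geq1$ each $h^{(\sigma)}$ is generic over $W$, $C$ and the earlier coefficients. If $\Psi$ is not surjective, then there is $j$ such that $h^{(0)}:W_j\to C_j$ is not surjective and
\[
\sum_{i<j}\dim W_i<\sum_{i\leq j}\dim C_i.
\]
If $h^{(0)}$ is also generic over $W$ and $C$, then the sum on the left may be taken over $i\leq j$.
\end{lem}
\begin{proof}
Consider the spectral sequence of the filtered map $\Psi$. Its page $\sigma$ consists of subspaces $W_i^\sigma\subseteq W_i$, quotients $C_j^\sigma$ of $C_j$, and differentials $W_i^\sigma\to C^\sigma_{i+\sigma}$. The spaces depend only on $W$, $C$ and the coefficients before $h^{(\sigma)}$. The differential is affine linear in $h^{(\sigma)}$, and its linear part is the pointwise scalar product with $h^{(\sigma)}$.

This linear part ranges over a space of matrices spanned by matrices of rank one. By the rank formula for such spaces \cite{Lov}, its generic rank is
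\[
\min_{T\subseteq\{1,\dots,\nu\}}\bigl(\rho(T)+\rho'(T^c)\bigr).
\]
Here $\rho(T)$ is the rank of the projection of $W_i^\sigma$ to the points of $T$, and $\rho'(T^c)$ is the dimension of the image in $C^\sigma_{i+\sigma}$ of the coordinates outside $T$. Both functions are submodular and depend only on cardinality, so they are concave functions of the cardinality. The minimum is therefore attained when $T$ is empty or everything. Thus the differential has maximal rank whenever $h^{(\sigma)}$ is generic.

Choose $j$ with $C_j^\infty\neq0$. No differential into order $j$ is surjective, so the generic ones are injective. Hence for $i<j$ all of $W_i$ cancels against targets of order at most $j$. The same is true for $i=j$ if $h^{(0)}$ is generic. Part of $C_j$ survives, which gives the inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We induct on $n$. For $n\leq2$, the Hilbert series is known \cite{Fro}, and every strongly stable ideal is almost revlex. If $r<n$, then $x_n$ is a nonzerodivisor and we reduce to $n-1$ variables. So let $r\geq n\geq3$, and let $I$ be generated by generic forms.

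Write $\kappa=\kappa_{n,r}$ and $\bar\kappa=\kappa_{n-1,r}$, and let $t_0$ and $\bar t_0$ be the first degrees in which they are nonpositive. Then $t_0/d\to z=z_1(n,r)$ and $\bar t_0/d\to\pi=z_1(n-1,r)$. The function $\kappa$ increases strictly before $\bar t_0$. It is nonincreasing from $\bar t_0-1$ to $t_0$. For $r=n$ this is the unimodality of the Hilbert function of a complete intersection. For $r>n$ it follows from Lemma \ref{Zeros}, which also shows that $\bar\kappa$ is strictly decreasing near $\bar t_0$.

By Theorem \ref{Koszul}, $R/I$ has Hilbert function $\kappa$ below $z$. By induction, $R/(I,x_n)$ has Hilbert function $\bar\kappa$ before $\bar t_0$ and vanishes from then on. Let $\mathcal B_t$ be the set of standard monomials of $I$ of degree $t$. For $t<\bar t_0$, multiplication by $x_n$ is injective into degree $t$. So $\mathcal B_t$ is the union of $x_n\mathcal B_{t-1}$ and the standard monomials of $\bar I$ of degree $t$.

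For $\bar t_0\leq t\leq t_0$, let $s$ be least with $\kappa(s)\geq\max\{0,\kappa(t)\}$, and put $a=t-s$. Let $\Sigma$ consist of the $\max\{0,\kappa(t)\}$ smallest elements of $\mathcal B_s$. Then $\Sigma=x_n\mathcal B_{s-1}\cup\bar\Sigma$, where $\bar\Sigma$ is a set of standard monomials of $\bar I$. We claim that
\begin{equation}\label{Goal}
I_t+x_n^aK\Sigma=R_t.
\end{equation}

We first deduce the theorem from \eqref{Goal}. We have $\dim(R/I)_t\geq\kappa(t)$ for $t<t_0$. For $r=n$ this is clear, and for $r>n$ it follows from Theorem \ref{Koszul} for $r-1$ forms. So $x_n^a\Sigma$ is a basis of $(R/I)_t$, and the Hilbert series is as stated. For $t\geq\bar t_0$ we have
\[
\mathcal B_t\subseteq x_n\mathcal B_{t-1}\subseteq x_n^{t-\bar t_0+1}\mathcal B_{\bar t_0-1},
\]
and $x_n^a\Sigma$ consists of the smallest elements of the last set. These monomials are independent modulo $I$, so they are standard. Hence $\mathcal B_t$ consists of the smallest elements of $x_n\mathcal B_{t-1}$. This gives the almost revlex condition in degrees $\geq\bar t_0$. In lower degrees no minimal generator involves $x_n$, and the inductive hypothesis applies.

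It remains to prove \eqref{Goal}. If $r=n$, the Hilbert function is symmetric, so $\Sigma$ is $\mathcal B_s$ or empty. Then \eqref{Goal} is Stanley's Theorem \cite{Sta} that a general complete intersection has the strong Lefschetz property. Let $r>n$. We may assume that $t/d\to\eta\in[\pi,z]$.

{\it Case 1: $\eta=z$.} Then $s=o(d)$. Choose $L=o(d^{n-1})$ with $\dim R_s+|\kappa(t)|+wd^{n-2}=o(L)$, and take $f$ generic through $L$ generic points. The monomials $x_n^a\Sigma$ are independent on these points. By Corollary \ref{Eval}, the cokernel in \eqref{Goal} is a quotient $C$ of $K^L$ of dimension $L-|\Sigma|$. The values of the syzygies form a space $W$ of dimension $L-\kappa(t)\geq\dim C$. Lemma \ref{Perturb} with $b=1$ shows that \eqref{Goal} holds for $f+\tau h$.

{\it Case 2: $\eta=\pi$.} Then $a=o(d)$. It suffices to prove that $I_t$ and $x_n^a\bar\Sigma$ span $(R/(x_n^{a+1}))_t$. Choose $\nu=o(d^{n-2})$ with $(a+w)d^{n-3}=o(\nu)$. Take $f$ in $\bR$, generic through $\nu$ generic points. Corollary \ref{Eval} in $n-1$ variables applies in each of the degrees $s,\dots,t$. We are in the setting of Lemma \ref{Perturb} with $b=a+1$ and
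\[
\dim W_i=\nu-\bar\kappa(t-i),\qquad\dim C_i=\nu\ \ (i<a),\qquad\dim C_a=\nu-|\bar\Sigma|.
\]
The differences $\dim W_i-\dim C_i$ are first nonnegative and then nonpositive. Their sum is $|\bar\Sigma|+\kappa(s-1)-\kappa(t)=0$. So all their partial sums are nonnegative, and the lemma gives \eqref{Goal} for $f+\tau h$.

{\it Case 3: $\pi<\eta<z$.} Then $s/d\to\beta(\eta)$. Take $\nu,b,\fa,f$ and $M$ as in Section \ref{Thick}, with $q=r$. Put $r'=r-n+1\geq2$. For each of the exponents $a$ and $a+1$ we have $\psi_{t\pm w}=O(wd^{n-2})$. So for $\fc=\fc_j$, \eqref{Count} gives
\[
\Delta_{t\pm w}=(r'j-b+o(b))\nu.
\]
By Theorem \ref{Bars}(2) and \eqref{Use}, the map \eqref{Map} is surjective in degree $t$ for $j\leq j_1=\lfloor4b/(5r')\rfloor$. It is injective for $j=j_2=\lceil3b/4\rceil$.

Let $\Lambda_\tau=(\bar f+\tau\bar h)_s+K\bar\Sigma\subseteq\bR_s$, and let $\Lambda_0$ be its limit in the Grassmannian as $\tau\to0$. The forms $\bar f+\tau\bar h$ are generic, so these spaces have codimension $\bar\kappa(s)-|\bar\Sigma|$. The limit contains $(\bar f)_s$, and it depends on $h$ only through $\bar h$. For $f+\tau h$, statement \eqref{Goal} is the surjectivity of
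\[
\Phi_\tau:\bigoplus_iR_{t-d_i}\oplus(\Lambda_\tau+x_nR_{s-1})\to R_t,\qquad
((a_i),y)\mapsto\sum a_i(f_i+\tau h_i)+x_n^ay.
\]
The surjectivity of \eqref{Map} for $j=0$ and exponent $a+1$ shows that $\Phi_0$ has image $\fa_t$. So its cokernel is $C=A^\nu$, where $A=K[x_n]/(x_n^b)$. As $x_n^a\in\fa$, the derivative of $\Phi_\tau$ induces the map $\Psi$ of Lemma \ref{Perturb}. Here $W$ is the space of restrictions to $Z$ of the vectors $(a_i)$ occurring in $\ker\Phi_0$.

By Theorem \ref{Points}(1), the image of $\Lambda_0+x_nR_{s-1}$ in $M_s$ has dimension $\kappa(t)$, while $\dim\fa_t/(f)_t=\kappa(t)-b\nu$. So the kernel of $x_n^a$ on this image has dimension $b\nu$. It embeds in the first Koszul homology of $f$ on $R/(x_n^a)$. Injectivity for $j_2$ and exponent $a$ therefore gives
\[
\sum_{i<j_2}\dim W_i=b\nu.
\]
On the other hand, $W$ contains the restrictions of all syzygies over $R/(x_n^{a+1})$. For $j\leq j_1$, surjectivity and \eqref{Count} show that those with entries in $\fc_j$ have codimension $r'j\nu$. Hence
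\[
\sum_{i<j}\dim W_i\geq r'j\nu\qquad(j\leq j_1).
\]
Since $r'\geq2$ and $r'j_1\geq j_2$, we obtain $\sum_{i<j}\dim W_i\geq(j+1)\nu$ for all $1\leq j<b$. Only $j=0$ remains possible in Lemma \ref{Perturb}. But the syzygies over $R/(x_n^{a+1})$ give a symmetric subspace of $W_0$ of dimension $r'\nu$ that does not depend on $h$. By the same lemma with $b=1$, the map $h^{(0)}:W_0\to C_0$ is surjective. So $\Psi$ is surjective, and \eqref{Goal} holds for $f+\tau h$.

In each case the forms $f+\tau h$ are generic, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lef}]
Setting the last variables equal to zero preserves the almost revlex property and commutes with taking revlex initial ideals. The last variable is a strong Lefschetz element modulo an almost revlex ideal \cite{HW}. Since $\ini(I+(x_n^a))=\ini(I)+(x_n^a)$, it is a strong Lefschetz element modulo $I$, and likewise for each linear section. The formula for the Hilbert series follows from the identity $[(1-T^a)[H]]=[(1-T^a)H]$ of \cite{Fro}.
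\end{proof}

\section{A Conjecture}
The near equality of the degrees enters through the one-variable case of Theorem \ref{Koszul} and through Lemma \ref{Zeros}. For widely different degrees, the higher Koszul homology modules need not be stable, and our induction breaks down. We expect that the quotient ring itself remains stable.

\begin{con}
Let $r\geq n\geq2$, and suppose that $d_i/d$ tends to a positive limit for each $i$. Then the quotient of $R$ by generic forms of degrees $d_1,\dots,d_r$ is stable, with profile the rescaled limit of the Hilbert function predicted by Fr\"oberg.
\end{con}

\end{document}
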